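\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,total={6in,9in}]{geometry}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}\newcommand{\OO}{\mathcal O}
\newcommand{\Sg}{\mathcal S}\newcommand{\FF}{\mathcal F}
\newcommand{\ve}{\varepsilon}\newcommand{\bk}{\mathbf k}\newcommand{\be}{\mathbf e}
\newcommand{\dv}{\operatorname{div}}\newcommand{\bs}{\boldsymbol\sigma}
\newtheorem{theorem}{Theorem}\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}\newtheorem{remark}{Remark}

\begin{document}
\title{\sc Global weak solutions through contact for a fluid-elastic structure interaction problem with the Navier slip boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the 2D Navier--Stokes equations coupled, through the Navier slip condition, to an undamped, linearly elastic shell that moves both tangentially and normally. Muha and \v Cani\'c constructed weak solutions for a short time and a small initial displacement. We prove that a weak solution exists for all times, for every embedded initial configuration and all initial data of finite energy. The shell may hit the rigid boundary, touch itself from either side, and form cusps. The solution satisfies the energy inequality and the balance of mass, and no interpenetration occurs. Where two arcs meet on the side facing away from the fluid, it obeys the frictionless Signorini law. At the other contacts of the shell with itself we require only that the reaction have zero resultant. We also show that for some smooth data every weak solution degenerates in finite time, so that a global theory has to allow contact.
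\end{abstract}

\section{Introduction}
We study a moving boundary fluid-structure interaction (FSI) problem in which a viscous, incompressible fluid slips, with friction, along a thin elastic wall. The model is due to Muha and \v Cani\'c \cite{MC16}. One of their reasons for introducing it was to describe contact, as in the closure of a heart valve. Their weak solution starts from a small displacement and exists as long as a harmonic parametrization of the fluid domain remains invertible. They left contact as a direction for further work.

The no-slip condition tends to prevent contact with a beam; see \cite{GH16} and the recent work \cite{Liu}. Slip changes this. For a viscoelastic beam that moves transversally, Tawri and Ward \cite{TW} showed that a sufficient pressure drop closes a channel in finite time.

The existence theory with slip has been extended in several directions. The compactness argument of \cite{MC16} was revisited in \cite{MC19}. Stochastic forcing was treated in \cite{Tawri}, and compressible fluids in \cite{LMN}. M\^indril\u a and Roy \cite{MR} obtained large weak solutions in 3D for shells with radial displacement. \v Ce\v s\'ik, Kampschulte and Schwarzacher \cite{CKS} treated viscoelastic bulk solids. All these solutions stop at or before the first contact, and the evolution after contact is described as widely open in \cite{MR}. The no-slip theory of Kampschulte, Schwarzacher and Sperone \cite{KSS} for beams with vector displacement also stops at the first collision. There, cusps are excluded by a singular term in the elastic energy.

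Solutions that continue past collisions are known for rigid bodies, without slip \cite{SST,Fei} and with slip \cite{CN}. For elastic structures, the closest result is that of Casanova, Grandmont and Hillairet \cite{CGH}. It concerns the no-slip condition and a beam that is a graph over a flat bottom, and it uses test functions that vanish near the contact. A compressible fluid interacting with a viscoelastic solid is treated in \cite{KMT}.

In the present paper we prove {\em global existence for the model of \cite{MC16}, without smallness and through every kind of degeneration}. To our knowledge this is the first existence result past contact for an elastic structure with slip. The proof has three main parts.

First, the friction on the shell controls the velocity in $L^2_tL^4_x$, with a constant that does not depend on the shape of the fluid domain. The underlying embedding is due to Bucur, Chambolle, Giacomini and Nahon \cite{BCGN}.

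Second, we bound the contact force on every arc that borders the fluid. To do so we push the arc into the fluid, and we carry the displaced volume far away by a flow that transports everything in its path. The device is related to the scalar pressure of \cite{KSS}. Measure-valued contact forces for solids without a fluid were constructed in \cite{CGK}.

Third, the remaining part of the boundary of each fluid component has zero $\frac23$-dimensional Hausdorff measure. An $L^4$ velocity carries no flux through such a set. This yields compactness.

Our approximations penalize the normal jump of the velocity, as G\'erard-Varet and Hillairet \cite{GVH} did for rigid bodies. They are kept embedded by a repulsive potential similar to the knot energies of O'Hara \cite{OH}.

\section{Problem description}
The reference domain $\Omega\subset\R\times(0,\infty)$ is a convex polygon with faces $\Gamma_0,\dots,\Gamma_m$. Angles equal to $\pi$ are allowed. The face $\Gamma=\Gamma_0=(0,L)\times\{0\}$ is elastic, and the closed arc $\Sigma=\partial\Omega\setminus\Gamma$ is rigid. Let $\T$ be a circle of length $|\partial\Omega|$, with distance $d$. Let $\gamma_0:\T\to\partial\Omega$ be the counterclockwise arc length parametrization with $\gamma_0(s)=(s,0)$ on $[0,L]$. We identify faces with their parameter intervals, and we extend functions on $\Gamma$ by zero to $\T$.

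For a displacement $\eta\in H^2_0(\Gamma)^2$ we write
\[
\gamma=\gamma_0+\eta,\qquad S=|\partial_s\gamma|,\qquad N=(\partial_s\gamma_2,-\partial_s\gamma_1)=S\nu,\qquad dl=S\,ds,
\]
and $\tau$ is the unit tangent. Let $\E$ be the set of $\eta$ for which $\gamma$ is injective and counterclockwise and $S>0$. These curves are bi-Lipschitz, and $\E$ is open for the $C^1$ norm. Let $\overline\E$ be its $C^1$ closure in $H_0^2(\Gamma)^2$. For $\eta\in\overline\E$ the winding number of $\gamma$ takes only the values $0$ and $1$. The fluid domain $\Omega^\eta$ is the open set where it equals $1$. We write $\Omega(t)=\Omega^{\eta(t)}$, $v=\partial_t\eta$ and $\nabla^\perp=(-\partial_y,\partial_x)$.

\medskip\noindent{\bf The fluid.} With $\bs=-p\,\mathrm{Id}+2\mu Du$, where $Du$ is the symmetric gradient,
\begin{equation}\label{NS}
\rho_F(\partial_tu+u\cdot\nabla u)=\dv\bs,\qquad\dv u=0\qquad\text{in }\Omega(t).
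\end{equation}
Each rigid face $\Gamma_i$ carries one of four conditions:
\begin{enumerate}
\item dynamic pressure: $p+\frac{\rho_F}2|u|^2=P$ and $u\cdot\tau=0$;
\item no slip: $u=0$;
\item Navier slip: $u\cdot\nu=0$ and $u\cdot\tau+\alpha_i\bs\nu\cdot\tau=0$;
\item symmetry: $u\cdot\nu=0$ and $\partial_\nu(u\cdot\tau)=0$.
\end{enumerate}
The union of the faces of type 1 is $\Sigma_P$, and we set $P=0$ elsewhere.

\medskip\noindent{\bf The structure and the coupling.} Let $\mathcal L_e:H^2_0(\Gamma)^2\to H^{-2}(\Gamma)^2$ be linear, continuous, symmetric and coercive. Let $\rho$ be the density of the shell times its thickness. On $\Gamma$, with fluid quantities evaluated at $\gamma(t,s)$,
\begin{equation}\label{shell}
\rho\,\partial_tv+\mathcal L_e\eta=-S\bs\nu,\qquad(u-v)\cdot\nu=0,\qquad(v-u)\cdot\tau=\alpha\,\bs\nu\cdot\tau .
\end{equation}

\noindent{\bf The data.} The initial values of $(\eta,u,v)$ are $(\eta_0,u_0,v_0)$. We assume
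\begin{equation}\label{data}
\eta_0\in\E,\quad u_0\in L^2(\Omega^{\eta_0})^2,\quad v_0\in L^2(\Gamma)^2,\quad P\in L^2_{\rm loc}([0,\infty);L^2(\Sigma_P)),
\end{equation}
together with the usual compatibility conditions: $\dv u_0=0$, and $(u_0-v_0)\cdot\nu=0$ off $\Sigma_P$.

To treat all faces together, put $[u]=u\circ\gamma-v$ on $\T$. For test functions $(q,\psi)$ put $[q]=q\circ\gamma-\psi$. Let $\Pi=\tau\otimes\tau$ on faces of type 1, $\Pi=\mathrm{Id}$ on faces of type 2, and $\Pi=\nu\otimes\nu$ on all other faces, including $\Gamma$. The kinematic conditions then read $\Pi[u]=0$. Let $\beta=1/\alpha$ on $\Gamma$, $\beta=1/\alpha_i$ on faces of type 3, and $\beta=0$ elsewhere.

\section{Weak formulation}
\subsection{The energy and two estimates that do not depend on the geometry}
The energy and the dissipation are
\[
E=\frac{\rho_F}2\int_{\Omega(t)}|u|^2+\frac\rho2\int_\Gamma|v|^2ds+\frac12\langle\mathcal L_e\eta,\eta\rangle,\qquad
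\mathcal D=2\mu\int_{\Omega(t)}|Du|^2+\int_\T\beta|[u]|^2dl .
\]
Smooth solutions satisfy $E'+\mathcal D=-\int_\Sigma Pu\cdot\nu$. The constants in the Korn and trace inequalities blow up near contact. The next lemma replaces them. Its first estimate is that of \cite[Section 5.1]{BCGN}, and we include the short proof.

\begin{lemma}\label{universal}
There is $C$ such that, for all $\eta\in\E$, $v\in L^2(\Gamma)^2$ and solenoidal $u\in H^1(\Omega^\eta)^2$,
\begin{align}
\|u\|_{L^4(\Omega^\eta)}^2&\le C\Big(\|u\|_{L^2}\|Du\|_{L^2}+\int_\T|u\circ\gamma|^2dl\Big),\label{L4}\\
\int_\T|u\circ\gamma|^2dl&\le C\Big(1+E^{3/2}+\mathcal D+\int_\T|\Pi[u]|^2dl\Big).\label{trace}
\end{align}
\end{lemma}
\begin{proof}
Let $A$ be the bracket in \eqref{L4}, and let $\xi$ be a unit vector. The derivative of $1_{\Omega^\eta}(u\cdot\xi)^2$ in the direction $\xi$ is a measure of mass at most $2A$. Hence the supremum of this function on lines parallel to $\xi$ has integral at most $2A$. By Fubini's theorem, $\int(u\cdot\xi)^2(u\cdot\xi^\perp)^2\le4A^2$. Apply this with $\xi=(1,0)$ and $\xi=(1,1)/\sqrt2$, and use $|u|^4=4u_1^2u_2^2+(u_1^2-u_2^2)^2$. This gives \eqref{L4}.

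Since $S\le C(1+E^{1/2})$, we have $\int_\Gamma|u\circ\gamma|^2dl\le C(\mathcal D+1+E^{3/2})$. Fix $X_0\in\Omega$ and a field $a\in C_c^\infty(\R^2)^2$ with $a(X)=X-X_0$ on $\overline\Omega$. Integrate over $\Omega^\eta$ the identity
\[
\dv\big((u\cdot a)u+\tfrac12|u|^2a\big)=2(Du\,a)\cdot u+u\otimes u:\nabla a+\tfrac12|u|^2\dv a .
\]
On $\Sigma$ we have $a\cdot\nu\ge c>0$ and $|u_\nu u_\tau|\le|u||\Pi u|$. The boundary integrand there is therefore
\[
\big(\tfrac32u_\nu^2+\tfrac12u_\tau^2\big)a\cdot\nu+u_\nu u_\tau\,a\cdot\tau\ \ge\ c'|u|^2-C|\Pi u|^2 .
\]
This proves \eqref{trace}.
\end{proof}

\subsection{Contact}
Let $\eta\in L^\infty_{\rm loc}([0,\infty);H^2_0)\cap W^{1,\infty}_{\rm loc}([0,\infty);L^2)$ take values in $\overline\E$. By interpolation, $\eta$ is locally $\frac14$-H\"older continuous in time with values in $C^1$. Put
\[
\OO=\{(t,X):X\in\Omega(t)\},\qquad\mathcal B=\{(t,\gamma(t,s)):t\ge0,\ s\in\T\}.
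\]
A point of $\mathcal B$ is {\em free} if it has exactly one preimage $s$ and $S(t,s)>0$.

Consider a cylinder $Z=I\times(-r,r)^2$ in some positively oriented Cartesian coordinates $(x,y)$, where $I$ is bounded and open in $[0,\infty)$. We call $Z$ a {\em dry cylinder} if the following holds near $\overline Z$. The curve consists of two arcs $\gamma(t,J^\pm)$, where $J^\pm$ are disjoint intervals containing no vertex and $\pm\partial_s\gamma_1>0$ on $J^\pm$. These arcs are graphs of functions $h^-\le h^+$ with $|h^\pm|<r$, and
\[
\OO\cap Z=(Z\cap\{y>h^+\})\cup(Z\cap\{y<h^-\}).
\]
The two sets on the right are the {\em sides} of $Z$. The arcs may touch on an arbitrary closed set, and one of them may be rigid.

A point of $\mathcal B$ is {\em regular} if it is free or lies in a dry cylinder. The other points form the closed {\em singular set} $\Sg$. It consists of the contacts on the fluid side, the images of zeros of $S$, the contacts of three or more arcs, and the contacts at a vertex. We call a parameter $(t,s)$ free, regular or singular if its image is. A {\em dry pair} is a triple $(t,s,s')$ with $s\ne s'$ such that $\gamma(t,s)=\gamma(t,s')$ is regular.

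Near a regular point the fluid occupies one or two Lipschitz regions. By Korn's inequality, a field with $u,Du\in L^2(\OO)$ therefore has a trace at regular parameters, taken from the fluid adjacent to the arc in question. From now on, boundary integrals containing traces, including the one in $\mathcal D$, are taken over regular parameters.

\subsection{Weak solutions}
Test velocities may jump across a dry contact. A {\em test pair} consists of $\psi\in L^2(0,\infty;H^2_0)\cap H^1(0,\infty;L^2)$, vanishing for large $t$, and a finite sum
\[
q=q_0+\sum_{j\ge1}1_{\OO_j}q_j\quad\text{on }\OO .
\]
All $q_j$ belong to $(H^1\cap L^\infty)((0,\infty)\times\R^2)$ and have bounded support. For $j\ge1$, the set $\OO_j$ is a side of a dry cylinder in which $q_j$ is compactly supported. We require:
\begin{itemize}
\item[(T1)] $\dv q=0$ in $\OO$, $\dv q_0=0$ near $\mathcal B$, and $\dv q_j=0$ near the arc bounding $\OO_j$;
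\item[(T2)] $\Pi[q]=0$ at regular parameters;
\item[(T3)] each point of $\Sg$ has a neighborhood $V$ and a vector function $c(t)$ such that $q_0=c(t)$ in $V$, and $\psi(t,s)=c(t)$ whenever $(t,\gamma(t,s))\in V$;
\item[(T4)] $(\psi(t,s)-\psi(t,s'))\cdot\nu(t,s)\le0$ for all dry pairs.
\end{itemize}
Note that $\psi$ is continuous, and that (T3) forces $c=0$ near points of $\Sg$ on $\Sigma$. Multiplying \eqref{NS} by $q$ and \eqref{shell} by $\psi$, and integrating by parts, leads to the expression
\begin{align*}
\FF(q,\psi)={}&\int_0^\infty\!\!\int_{\Omega(t)}\big(2\mu Du:Dq-\rho_Fu\cdot\partial_tq-\rho_Fu\otimes u:\nabla q\big)
+\int_0^\infty\Big(\langle\mathcal L_e\eta,\psi\rangle-\rho\int_\Gamma v\cdot\partial_t\psi\Big)\\
&+\int_0^\infty\!\!\int_\T\Big(\beta[u]\cdot[q]+\frac{\rho_F}2([u]\cdot\nu)\,u\cdot q+Pq\cdot\nu\Big)dl\,dt
-\rho_F\int_{\Omega^{\eta_0}}u_0\cdot q(0)-\rho\int_\Gamma v_0\cdot\psi(0).
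\end{align*}
If $\Pi[u]=0$, the term containing $[u]\cdot\nu$ vanishes off $\Sigma_P$.

\begin{definition}[Weak solution]\label{def}
A pair $(u,\eta)$ is a weak solution on $(0,\infty)$ if the following hold.
\begin{enumerate}
\item $\eta$ is as in Section 3.2 and $\eta(0)=\eta_0$. Moreover $u\in L^\infty_tL^2_x$ and $Du\in L^2_tL^2_x$ on $\OO$, locally in time, $\dv u=0$, and $\Pi[u]=0$ at regular parameters.
\item $\FF(q,\psi)\ge0$ for every test pair.
\item There is a flux $j\in L^2_{\rm loc}([0,\infty);L^2(\Sigma_P))$, equal to $u\cdot\nu$ at regular parameters, such that for all $\theta\in C^1_c([0,\infty)\times\R^2)$
\begin{equation}\label{mass}
\int_\OO(\partial_t\theta+u\cdot\nabla\theta)+\int_{\Omega^{\eta_0}}\theta(0)=\int_0^\infty\!\!\int_{\Sigma_P}j\theta .
\end{equation}
\item With $E_0$ the energy of the initial data, for almost every $t$,
\begin{equation}\label{energy}
E(t)+\int_0^t\mathcal D\le E_0-\int_0^t\!\!\int_{\Sigma_P}Pj .
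\end{equation}
\end{enumerate}
\end{definition}

If equality holds in (T4), then $-(q,\psi)$ is also a test pair, so $\FF(q,\psi)=0$. In particular, the usual weak form of \eqref{NS}--\eqref{shell} holds away from contact, both before and after collisions. At dry pairs, condition 2 is the Signorini law: the reactions on the two arcs are normal, opposite and repulsive. Condition (T3) says that the reaction on $\Sg$ has zero resultant away from $\Sigma$.

\begin{remark}
The low regularity of the interface does not deprive us of test pairs. If $Q$ is smooth, solenoidal and compactly supported away from $\Sigma$ and $\Sg$, then $(Q,Q\circ\gamma)$ is a test pair. There are also pairs with tangential slip. Write a regular elastic arc as $y=h(t,x)$. Then $h\in L^\infty H^2$, and $\partial_th\in L^2H^{1/2}$ by the kinematic condition. Let $\tilde h(t,\cdot,\lambda)$ be the mollification of $h$ at scale $|\lambda|$ by an even kernel. Then $\tilde h\in L^\infty W^{2,4}$ and $\partial_t\tilde h\in L^2H^1$. The local solution $\lambda(t,x,y)$ of $y=\lambda+\tilde h(t,x,\lambda)$ therefore has $\nabla\lambda\in H^1\cap L^\infty$. For a smooth $\theta$ with small support, $(\nabla^\perp(\theta\lambda),0)$, restricted to the side adjacent to the arc, is a test pair. Its trace is $-\theta\,(1,\partial_xh)$.
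\end{remark}

\section{Main Result}
\begin{theorem}[Global existence]\label{main}
Let $\rho_F,\rho,\mu,\alpha,\alpha_i$ be positive, and let the data satisfy \eqref{data}. Then there is a weak solution on $(0,\infty)$. For every $T<\infty$ it satisfies
\[
\operatorname*{ess\,sup}_{(0,T)}E+\int_0^T\big(\mathcal D+\|u\|^2_{L^4(\Omega(t))}\big)dt\le C,
\]
where $C$ depends only on $T$, $E_0$, $\|P\|_{L^2((0,T)\times\Sigma_P)}$, $\Omega$, $\mathcal L_e$ and the parameters.
\end{theorem}

Let $T^*=\inf\{t:\eta(t)\notin\E\}\in(0,\infty]$ be the first time of degeneration. On $[0,T^*)$ all points are free, and condition 2 is the weak formulation of \cite{MC16}, written on the moving domain. Thus Theorem \ref{main} removes the smallness of $\eta_0$, reaches $T^*$, and continues beyond it. Our hypotheses are stronger than those of \cite{MC16} in one respect. We take $P$ square integrable on $\Sigma_P$, rather than a functional on $H^1$. This covers the usual inlet and outlet data $P_i(t)$.

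One cannot hope for $T^*=\infty$ in general.

\begin{theorem}[Contact occurs]\label{contact}
For $P=0$ there are smooth compatible initial data with $\eta_0\in\E$ for which every weak solution has $T^*<\infty$.
\end{theorem}

In Section 5 we solve a penalized problem whose interface stays embedded. In Section 6 we prove strong convergence of the velocities as the penalty parameter tends to zero. In Section 7 we pass to the limit and prove both theorems.

\section{Approximate solutions}
\subsection{The repulsive potential}
Fix $\ve\in(0,1]$ and let $\bk(\xi)=\xi/|\xi|^{12}$. Writing $d=d(s,s')$ and $\bk=\bk(\gamma(s)-\gamma(s'))$, define
\[
W(\eta)=\iint_{\T^2}\frac{d^{12}\,ds\,ds'}{|\gamma(s)-\gamma(s')|^{10}},\qquad
F(s)=20\ve\int_\T d^{12}\,\bk\,ds',\qquad g(s)=\ve\int_\T d^{12}|\bk|\,ds'.
\]
These are finite on $\E$, and $|F|\le20g$. The map $\eta\mapsto F\in L^\infty$ is locally Lipschitz on $\E$ for the $C^1$ norm, and
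\begin{equation}\label{sym}
\int_\Gamma F\cdot\psi\,ds=-\ve W'(\eta)\psi=10\ve\iint d^{12}\,\bk\cdot(\psi(s)-\psi(s'))\,ds\,ds' .
\end{equation}

\begin{lemma}\label{sublevel}
For every $R$, the set $\{\eta\in\E:\|\eta\|_{H^2}+W(\eta)\le R\}$ is compact in $C^1$.
\end{lemma}
\begin{proof}
A $C^1$ limit $\eta$ of such displacements has $W(\eta)<\infty$ by Fatou's lemma. Since $\gamma$ is Lipschitz, a double point would make $W$ infinite. Suppose $S(s_0)=0$. Then $|\gamma(s)-\gamma(s')|\le Cr^{3/2}$ for $s,s'$ within $r$ of $s_0$. Hence $W\ge c\,r^{2+12-15}$ for all small $r$, which is impossible. The orientation is preserved in the limit.
\end{proof}

\subsection{Two tools}
We write $\bar u$ for the extension of $u$ by zero. The first tool is an elementary form of compactness in measure; compare \cite{RS}.

\begin{lemma}\label{measure}
Let $Y$ be a separable Hilbert space. Let $y_n$ be bounded in $L^\infty(0,T;Y)$, and let $D_n\ge0$ be bounded in $L^1(0,T)$. Suppose that, for almost every $t$, each subsequence along which $D_n(t)$ is bounded has a further subsequence along which $y_n(t)$ converges, and that all limits so obtained coincide. Then $y_n$ converges in $L^2(0,T;Y)$.
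\end{lemma}
\begin{proof}
For fixed $R$, the function $1_{\{D_n\le R,\,D_m\le R\}}\|y_n-y_m\|^2$ tends to zero almost everywhere as $n,m\to\infty$, and hence in $L^1$. The complementary set has measure at most $C/R$.
\end{proof}

The second tool concerns {\em graph regions} $\{|x|<r,\ h_n(t,x)<y<r'\}\subset\Omega_n(t)$. Here the lower boundary is a uniformly bi-Lipschitz arc of $\gamma_n$, and the $h_n$ are uniformly Lipschitz in $x$ and converge uniformly. For small $r$ these regions are star-shaped with respect to a fixed ball. Korn's inequality $\|u\|_{H^1}\le C(\|u\|_{L^2}+\|Du\|_{L^2})$ then holds on them with a uniform constant \cite{KO}. Flattening by $y\mapsto y-h_n$, and using the Ladyzhenskaya and trace inequalities on a fixed rectangle, gives:
\begin{itemize}
\item[(G)] If $u_n$ is bounded in $L^\infty L^2$ and $Du_n$ in $L^2L^2$, then $u_n$ is bounded in $L^2H^1\cap L^4L^4$ on graph regions. If in addition $\bar u_n$ converges in $L^2L^2$, then the traces on the arc converge in $L^2L^2$.
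\end{itemize}

\subsection{The penalized problem}
Put $\mathcal D_\ve=\mathcal D+\ve^{-1}\int_\T|\Pi[u]|^2dl$.

\begin{proposition}\label{approx}
There is a pair $(u,\eta)$ on $(0,\infty)$, with $\eta(0)=\eta_0$, $\eta(t)\in\E$ for all $t$, and $\dv u=0$, such that
\begin{equation}\label{pen}
\FF(q,\psi)+\frac1\ve\int_0^\infty\!\!\int_\T\Pi[u]\cdot[q]\,dl\,dt=\int_0^\infty\!\!\int_\Gamma F\cdot\psi\,ds\,dt .
\end{equation}
Here $\psi\in L^2H^2_0\cap H^1L^2$ and $q$ vanish for large $t$, and $q$ is any field that is solenoidal and of class $H^1\cap L^\infty$ in a neighborhood of $\overline\OO$. No boundary condition is imposed on $q$. For almost every $t$,
\begin{equation}\label{penE}
E(t)+\ve W(\eta(t))+\int_0^t\mathcal D_\ve\le E_0+\ve W(\eta_0)-\int_0^t\!\!\int_{\Sigma_P}Pu\cdot\nu .
\end{equation}
For every $T$, uniformly in $\ve$,
\begin{equation}\label{bounds}
\operatorname*{ess\,sup}_{(0,T)}(E+\ve W)+\int_0^T\Big(\mathcal D_\ve+\int_\T|u\circ\gamma|^2dl+\|u\|^2_{L^4}\Big)dt\le C .
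\end{equation}
\end{proposition}
\begin{proof}
{\em Step 1: Galerkin approximation of the fluid.} Let $V_m$ consist of the fields $\nabla^\perp\phi$ with $\phi$ a polynomial of degree at most $m$. We seek $\eta$ and $u(t)\in V_m$ such that, for all $q\in V_m$,
\begin{gather*}
\rho_F\frac d{dt}\int_{\Omega(t)}u\cdot q+\int_{\Omega(t)}(2\mu Du:Dq-\rho_Fu\otimes u:\nabla q)\\
+\int_\T\Big((\beta+\ve^{-1}\Pi)[u]\cdot q+\frac{\rho_F}2([u]\cdot\nu)\,u\cdot q+Pq\cdot\nu\Big)dl=0,\\
\rho\,\partial_tv+\mathcal L_e\eta=S(\beta+\ve^{-1}\Pi)[u]+F\quad\text{on }\Gamma .
\end{gather*}
The initial values are $\eta_0$, $v_0$ and the $L^2(\Omega^{\eta_0})$ projection of $u_0$.

Use the moments $\int_{\Omega(t)}u\cdot q$ as unknowns. The mass matrix is positive definite, and by Green's formula the integrals of polynomials over $\Omega^\eta$ are locally Lipschitz in $\eta\in C^1$. The system is therefore a locally Lipschitz perturbation, on $\E\times L^2\times\R^{\dim V_m}$, of the group generated by the linear shell equation, with an integrable forcing. The contraction principle gives a local mild solution.

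Take $q=u(t)$, and use the energy identity of the linear shell equation. The transport theorem and the convective term produce $-\frac{\rho_F}2\int|u|^2[u]\cdot\nu\,dl$, which cancels the cubic boundary term. This gives \eqref{penE}, with equality for the projected data. By \eqref{trace},
\[
\Big|\int_{\Sigma_P}Pu\cdot\nu\Big|\le\tfrac12\mathcal D_\ve+C\|P\|_{L^2}^2+C\|P\|_{L^2}(1+E).
\]
Gronwall's lemma and Lemma \ref{universal} give \eqref{bounds}. By Lemma \ref{sublevel}, on bounded time intervals $\eta$ stays in a $C^1$-compact subset of $\E$. The solution is therefore global.

{\em Step 2: the limit $m\to\infty$.} Along a subsequence, $\eta_m\to\eta$ in $C([0,T];C^1)$ for every $T$, and $\eta(t)\in\E$. For each polynomial solenoidal $q$, the function $\int\bar u_m\cdot q$ is bounded in $W^{1,1}(0,T)$. We may assume that all these functions converge almost everywhere.

Fix such a time $t$, and a subsequence along which the dissipation at time $t$ is bounded. By Lemma \ref{universal} and interior compactness, $\bar u_m(t)$ is relatively compact in $L^2(\R^2)$. The difference of two limit points is solenoidal in the simply connected Lipschitz domain $\Omega(t)$, so it equals $\nabla^\perp\phi$ with $\phi\in H^1(\Omega(t))$. It is orthogonal to every $V_m$. Polynomials are dense in $H^1(\Omega(t))$, so it vanishes.

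Lemma \ref{measure} gives $\bar u_m\to\bar u$ in $L^2L^2$, and (G) gives strong convergence of the traces. The velocities $v_m$ converge weakly and enter the equations linearly. We obtain \eqref{pen} for $q$ in the span of the fields $\theta(t)\nabla^\perp\phi$ with $\phi$ a polynomial. Lower semicontinuity gives \eqref{penE} and \eqref{bounds}.

{\em Step 3: general test functions.} By polynomial approximation and mollification, \eqref{pen} extends to solenoidal fields in $(H^1\cap L^\infty)((0,\infty)\times\R^2)$. Here we use that $u\in L^4L^4$, by (G). Now let $q$ be solenoidal only near $\overline\OO$. On a short time interval it has a stream function in a simply connected neighborhood of $\overline{\Omega(t)}$. Cutting off this stream function and using a partition of unity in time reduces to the previous case.
\end{proof}

\section{Convergence of approximate solutions}
\subsection{Weak and weak* convergence}
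Let $(u_n,\eta_n)$ be given by Proposition \ref{approx} with $\ve_n\to0$. The index $n$ marks all associated objects. By \eqref{bounds}, along a subsequence and for every $T$,
\[
\eta_n\to\eta\ \text{ in }C([0,T];H^\sigma),\ \sigma<2,\qquad
(\eta_n,v_n,\bar u_n)\overset*\rightharpoonup(\eta,v,\bar u)\ \text{ in }L^\infty(0,T;H^2\times L^2\times L^2).
\]
Hence $\eta(t)\in\overline\E$. The curves have zero area, and the winding number is stable off the curve. Therefore $1_{\Omega_n(t)}\to1_{\Omega(t)}$ almost everywhere, $\bar u$ vanishes outside $\OO$, $\dv u=0$ in $\OO$, and $1_{\Omega_n}Du_n\rightharpoonup1_\OO Du$ in $L^2L^2$.

We work on $[0,T]$ and take a diagonal sequence in $T$. Fix a ball $B$ that contains all the curves for $t\le T$ in a compact subset.

\subsection{The geometry of the limit}\label{geometry}
Let $K(t)$ be the compact set consisting of the vertices of $\Omega$ and the points $\gamma(t,s)$ with $S(t,s)=0$.

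Let $(t_0,X)\in\mathcal B$ with $X\notin K(t_0)$. The preimages $s_1,\dots,s_k$ of $X$ are isolated, hence finite in number. The arcs through $X$ are mutually tangent, since a transversal crossing would persist for $\gamma_n$. Take coordinates centered at $X$ with the common tangent as $x$-axis. Let $\delta\le\delta_0$, where $\delta_0\le1/4$ is an absolute constant fixed in Lemma \ref{direction}. We can choose disjoint intervals $J_i\ni s_i$, each within one face, then $r>0$, and then a time interval $I\ni t_0$, such that for $t\in I$ and large $n$:
\begin{itemize}
\item $\gamma_n(t,J_i)$ is a graph over an interval containing $[-2r,2r]$, with slope at most $\delta$, and with height at most $r/4$ in absolute value over $[-r,r]$;
\item the rest of the curve avoids $[-2r,2r]^2$;
\item $|\partial_s\gamma_{n,1}|$ on $J_i$, and $d^{12}$ on $J_i\times J_{i'}$ for $i\ne i'$, lie within a factor $1\pm\delta$ of positive constants.
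\end{itemize}
We call $I\times(-r,r)^2$ a {\em box}. For each $n$ the graphs are disjoint, so they are ordered, and the order does not depend on $t\in I$. Countably many boxes cover all the points under consideration. We pass to a diagonal subsequence along which the order in each of them is eventually independent of $n$. The same is then true in every box, since its order can be read off near its center.

A box is a {\em chart} if the region above all the graphs lies in $\Omega(t_0)$. The region below is covered by rotating the coordinates through $\pi$. In a chart, let $J$ be the interval of the top arc and $h_n$ its graph function. Stability of the winding number gives, for $t\in I$ and large $n$,
\[
\OO^J_n(t):=\{|x|<r,\ h_n(t,x)<y<r\}\subset\Omega_n(t).
\]
Hence $\partial_s\gamma_{n,1}>0$ on $J$, and $N_n\,ds=(\partial_xh_n,-1)\,dx$. The functions $h_n$ are bounded in $L^\infty H^2\cap W^{1,\infty}L^2$. We write $h$ and $\OO^J$ for the limits.

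The parameters $(t,s)\in I\times J$ with $|\gamma_1(t,s)|<r$ are called {\em wetted}. The union $\mathcal W$ of these sets over all charts is open, and it is covered by countably many charts.

In a dry cylinder the winding number of $\gamma_n$ equals $1$ above and below both arcs. Hence $h_n^-<h_n^+$, and $\Omega_n$ consists there of the two corresponding sides. At a free point the winding number jumps across a single arc. It follows that every regular parameter other than a vertex is wetted. It also follows that near any regular point $\Omega_n$ is the union of one or two graph regions.

The next lemma says that almost all of the boundary of a fluid component is wetted.

\begin{lemma}\label{pocket}
Let $U$ be a component of $\Omega(t)$. There is a compact set $K_U\supset K(t)$ with $\mathcal H^{2/3}(K_U)=0$ such that, near each $X\in\partial U\setminus K_U$, the set $U$ is the union of one or two regions $\OO^J(t)$ of charts centered at $(t,X)$. Moreover, there are Lipschitz functions $0\le\chi_k\le1$, vanishing near $K_U$, with $\chi_k\to1$ off $K_U$ and $\nabla\chi_k\to0$ in $L^{4/3}(\R^2)$.
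\end{lemma}
\begin{proof}
Divide $\Gamma$ into equal intervals $\Delta$ of length $\lambda$. If $S$ vanishes somewhere in $\overline\Delta$, then $\operatorname{diam}\gamma(\Delta)\le\lambda^{3/2}\|\partial_s^2\eta\|_{L^2(\Delta)}$. By H\"older's inequality, the sum of $(\operatorname{diam}\gamma(\Delta))^{2/3}$ over these intervals is at most $\lambda(L/\lambda)^{2/3}\|\partial_s^2\eta\|_{L^2}^{2/3}$. This tends to zero with $\lambda$, so $\mathcal H^{2/3}(K(t))=0$.

Consider a box centered at a point of $\partial U\setminus K(t)$, with limit graphs $h_1\le\dots\le h_k$ at time $t$. The components of the complement of the curve in the square are the top region, the bottom region, and the lenses $\{x_-<x<x_+,\ h_i<y<h_{i+1}\}$. Here $(x_-,x_+)$ is a component of $\{h_i<h_{i+1}\}$. A lens with both ends inside $(-r,r)$ is an entire component of the complement of the curve in $\R^2$. At most $2(k-1)$ lenses reach the sides of the square. Thus $U$ meets only finitely many of these regions.

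Let $X\in\partial U$ be a point of the square that is not a tip of one of these finitely many lenses. Each of the regions whose closure contains $X$ coincides near $X$ with the set above all the arcs through $X$, or with the set below them. This is the asserted description of $U$.

The points of $\partial U\setminus K(t)$ where the description fails are therefore locally finite in $\R^2\setminus K(t)$. Adding them to $K(t)$ gives a compact set $K_U$ with $\mathcal H^{2/3}(K_U)=0$. Cover $K_U$ by finitely many discs centered on it, with radii satisfying $\sum r_i^{2/3}<1/k$. The minimum $\chi_k$ of the standard cutoffs of these discs satisfies $\int|\nabla\chi_k|^{4/3}\le C/k$.
\end{proof}

\subsection{Bounds on the contact force}
We first show that the repulsive force pushes a wetted arc into the fluid, almost normally.

\begin{lemma}\label{direction}
There are absolute constants $\delta_0,C_0>0$ such that, at the wetted parameters of any chart and for large $n$,
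\[
g_n\le C_0F_{n,2}+C\ve_n,\qquad|F_{n,1}|\le C_0\delta\,g_n+C\ve_n .
\]
The constant $C$ depends on the chart.
\end{lemma}
\begin{proof}
The arc $J$ itself and the part of the curve outside $[-2r,2r]^2$ contribute $O(\ve_n)$ to $F_n$ and $g_n$. Any other arc of the box passes below $\gamma_n(t,s)=(x,h_n)$, at some vertical distance $\varrho>0$. Parametrize it by $x'=x-\varrho\xi$. Then
\[
\gamma_n(s)-\gamma_n(s')=\varrho\,(\xi,1+\vartheta),\qquad|\vartheta|\le\delta|\xi|,\qquad d^{12}ds'=\omega(1+O(\delta))\,\varrho\,d\xi,
\]
with a constant $\omega>0$. Moreover $|\bk(\xi,1+\vartheta)-\bk(\xi,1)|\le C\delta|\xi|(1+\xi^2)^{-6}$, and the range $|x'-x|>r$ contributes $O(\ve_n)$. The contributions of this arc to $F_n/20$ and to $g_n$ are therefore
\[
\ve_n\omega\varrho^{-10}\big(c_1\be_2+O(\delta)\big)+O(\ve_n)\qquad\text{and}\qquad\ve_n\omega\varrho^{-10}\big(c_2+O(\delta)\big)+O(\ve_n).
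\]
Here $c_1\be_2=\int_\R\bk(\xi,1)d\xi$ and $c_2=\int_\R|\bk(\xi,1)|d\xi$, so $c_1,c_2>0$. The constants in $O(\delta)$ are absolute. Sum over the arcs and take $\delta_0$ small.
\end{proof}

We use two standard facts about the connected open set $\R^2\setminus\Sigma$; see \cite[Chapter III]{Galdi} for the first. Every smooth compactly supported function with zero mean is the divergence of a smooth compactly supported field (Bogovskii). A distribution that annihilates all such fields with zero divergence is a gradient (de Rham).

We shall test with two families of pairs $(q_n,\psi_n)$.
\begin{itemize}
\item[(A)] $(Q,Q\circ\gamma_n)$, where $Q\in C_c^\infty(\R^2\setminus\Sigma)^2$ is solenoidal. Here $I=(0,T)$.
\item[(B)] Take a chart with $J\subset\Gamma$ or $J\subset\Sigma_P$. Let $a\in C_c^\infty(-r,r)$. Let $b$ be smooth, with $b=1$ for $y\le r/2$ and $b=0$ for $y\ge3r/4$. Put $\tilde q=b(y)a(x)\be_2$. If $J\subset\Gamma$, we also allow $\tilde q=b(y)\nabla^\perp(y\,a(x))$. The function $f=\dv\tilde q$ is supported inside the fluid. Choose $Q\in C_c^\infty(\R^2\setminus\Sigma)^2$ with $\dv Q=-f$ in $B$, by placing a compensating source outside $\overline B$. Set
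\[
q_n=1_{\OO_n^J}\tilde q+Q,\qquad\psi_n=1_{J\cap\Gamma}\,\tilde q\circ\gamma_n+Q\circ\gamma_n .
\]
\end{itemize}
Since $\gamma_n$ is embedded, $q_n$ extends to a smooth solenoidal field near the closure of the fluid domain. Thus $\theta(t)(q_n,\psi_n)$ is admissible in \eqref{pen} for $\theta\in C_c^\infty(I)$. In both families $\Pi[q_n]=0$ and $\beta[q_n]=0$. Let
\[
G_n(t)=\rho_F\int_{\Omega_n(t)}u_n\cdot q_n+\rho\int_\Gamma v_n\cdot\psi_n .
\]

\begin{lemma}\label{BV}
Each sequence $G_n$ is bounded in $L^\infty(I)$ and in $W^{1,1}_{\rm loc}$ of the interior of $I$. The functions $g_n$ are bounded in $L^1$ on compact subsets of $\mathcal W\cap((0,T)\times\Gamma)$.
\end{lemma}
\begin{proof}
The $L^\infty$ bound follows from \eqref{bounds}. In the fluid, $q_n$ and $\nabla q_n$ are bounded and $\partial_tq_n=0$. Moreover $\psi_n$ is bounded in $L^\infty H^2_0\cap W^{1,\infty}L^2$. Since $Q=0$ on $\Sigma$, formula \eqref{sym} gives
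\begin{equation}\label{transport}
\Big|\int_\Gamma F_n\cdot Q\circ\gamma_n\Big|\le10\|\nabla Q\|_\infty\,\ve_nW(\eta_n)\le C .
\end{equation}
By \eqref{pen} and \eqref{bounds} we obtain
\[
G_n'=R_n+\int_{J\cap\Gamma}F_n\cdot\tilde q\circ\gamma_n\,ds,\qquad\|R_n\|_{L^1(I)}\le C,
\]
where the integral is absent in case (A). Take $\tilde q=ba\be_2$ with $a\ge0$, and integrate against $\theta\ge0$. This gives $\iint\theta\,a\,F_{n,2}\le C$. Lemma \ref{direction} now bounds $g_n$. Since $|F_n|\le20g_n$, the bound on $G_n'$ follows for all the pairs.
\end{proof}

\subsection{Compactness}
\begin{proposition}\label{compact}
Along a subsequence, $\bar u_n\to\bar u$ in $L^2((0,T)\times\R^2)$. Moreover $\int\varphi\cdot v_n\,ds\to\int\varphi\cdot v\,ds$ in $L^2(0,T)$ for every $\varphi\in C_c(\mathcal W)^2$.
\end{proposition}
\begin{proof}
Take countably many charts covering $\mathcal W$, a countable dense set of functions $a$ in each, and a countable dense set of fields in (A). By Lemma \ref{BV} we may assume that all the corresponding $G_n$ converge almost everywhere. We apply Lemma \ref{measure} to $y_n=(\bar u_n,\int\varphi\cdot v_n\,ds)$, with $D_n$ the penalized dissipation.

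Fix a time $t$ outside the exceptional null set, and a subsequence along which $D_n(t)$ is bounded. By Lemma \ref{universal}, $\bar u_n(t)$ is bounded in $L^4$. It is also bounded in $H^1$ on compact subsets of $\Omega(t)$ and in charts. Along a further subsequence, $\bar u_n(t)$ therefore converges in $L^2(\R^2)$, and $v_n(t)$ converges weakly in $L^2(\Gamma)$. The limit satisfies $\Pi[u]=0$ at wetted parameters, since the penalty is bounded.

Let $(w,\zeta)$ be the difference of two such limits. Then $w\in L^4(\Omega(t))$ is solenoidal, it is of class $H^1$ in charts, and
\begin{equation}\label{kin}
w\cdot N=\zeta\cdot N\quad\text{at wetted parameters off }\Sigma_P .
\end{equation}
It suffices to show that $w=0$, and that $\zeta=0$ at wetted parameters.

{\em Step 1: a pressure.} Define the vector measure $\mathcal M$ by
\[
\langle\mathcal M,Q\rangle=\rho_F\int_{\Omega(t)}w\cdot Q+\rho\int_\Gamma\zeta\cdot Q\circ\gamma\,ds .
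\]
Since $G_n(t)$ converges, $\mathcal M$ annihilates the fields in (A). Hence $\mathcal M=\nabla p$ in $\R^2\setminus\Sigma$ for a distribution $p$. The measure $\mathcal M$ has compact support in $B$, so we may take $p=0$ near the complement of $B$. In $\Omega(t)$ we have $\nabla p=\rho_Fw$. Thus $p$ is an $H^1$ function on each $\OO^J(t)$.

{\em Step 2: its boundary values.} For a pair in (B) we have $\langle\mathcal M,Q\rangle=-\langle p,\dv Q\rangle=\int pf$. The convergence of $G_n(t)$ gives
\[
0=\int_{\OO^J(t)}(\nabla p\cdot\tilde q+p\dv\tilde q)+\rho\int_J\zeta\cdot\tilde q\circ\gamma\,ds=\int_J(pN+\rho\zeta)\cdot\tilde q\circ\gamma\,ds .
\]
On the arc, $\tilde q$ equals $(0,a)$ or $(-a,ya')$. It follows that
\begin{equation}\label{robin}
\rho\zeta=-pN\ \text{ at wetted parameters in }\Gamma,\qquad p=0\ \text{ at wetted parameters in }\Sigma_P .
\end{equation}
By \eqref{kin} and \eqref{robin}, the quantity $(\arctan p)\,w\cdot N$ equals $-\rho^{-1}S^2p\arctan p\le0$ at wetted parameters in $\Gamma$. It vanishes at wetted parameters in $\Sigma$.

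{\em Step 3: no flux through the rest of the boundary.} Let $U$ be a component of $\Omega(t)$, and let $\chi_k$ be as in Lemma \ref{pocket}. On the support of $\chi_k$, the boundary of $U$ is covered by finitely many charts. We may therefore apply the divergence theorem to $\chi_k(\arctan p)\,w$ in $U$. By Step 2 the boundary term is nonpositive, so
\[
\rho_F\int_U\frac{\chi_k|w|^2}{1+p^2}\le\frac\pi2\|w\|_{L^4}\|\nabla\chi_k\|_{L^{4/3}}\longrightarrow0 .
\]
Thus $w=0$ in every component. Now \eqref{kin} and \eqref{robin} give $p=0$, and then $\zeta=0$, at wetted parameters in $\Gamma$.
\end{proof}

By (G), the traces $u_n\circ\gamma_n$ converge in $L^2$ on compact sets of regular parameters. Since $\iint|\Pi[u_n]|^2dl\,dt\le C\ve_n$, the limit satisfies condition 1 of Definition \ref{def}.

\section{The limiting problem}
\subsection{Test functions}
Fix a test pair $(q,\psi)$ for the limit, and $T$ beyond its support. From now on let
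\[
q_n=q_0+\sum_{j\ge1}1_{\OO_{j,n}}q_j,
\]
where $\OO_{j,n}$ is the side determined by $\gamma_n$ that corresponds to $\OO_j$. By (T1), for large $n$ the field $q_n$ is solenoidal in the fluid, and it extends to a solenoidal field near its closure. Thus $(q_n,\psi)$ is admissible in \eqref{pen}. We claim that
\begin{equation}\label{Fconv}
\FF_n(q_n,\psi)\to\FF(q,\psi).
\end{equation}
The linear volume terms and the structure terms converge by weak convergence. By (T3), $\nabla q_n$ vanishes near $\Sg$. Away from $\Sg$, the products $u_n\otimes u_n$ are bounded in $L^2L^2$ by (G), and they converge in $L^1$ by Proposition \ref{compact}. This handles the convective term.

The friction term and the terms on $\Sigma_P$ vanish near singular parameters. Elsewhere they converge because the traces converge strongly. Off $\Sigma_P$, the cubic boundary term is $O(\sqrt{\ve_n})$ by \eqref{bounds}. This proves \eqref{Fconv}.

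It remains to treat the penalty term and the repulsive term in \eqref{pen}.

\subsection{The penalty term}
On $\Sigma$ we have $\Pi[q_n]=0$. The penalty term is therefore
\[
\int_0^T\!\!\int_\Gamma\Lambda_nm_n\,ds\,dt,\qquad\Lambda_n=\ve_n^{-1}[u_n]\cdot\nu_n,\qquad m_n=[q_n]\cdot N_n .
\]

\begin{lemma}\label{penalty}
This term tends to zero.
\end{lemma}
\begin{proof}
By (T3), $m_n$ is supported in a fixed compact set of regular parameters. By a partition of unity, it suffices to consider $\iint\Lambda_n\chi m_n$ for a smooth $\chi(t,s)$ supported near one such parameter. We first suppose that this parameter is not an end point of $\Gamma$, and we work in a small chart centered at its image. There the trace of $q_n$ is $\nabla^\perp\phi\circ\gamma_n$, for a fixed $\phi$ with
\[
\phi\in L^2H^2\cap H^1H^1,\qquad\nabla\phi\in L^\infty .
\]
Let $m$ be defined like $m_n$, with $\gamma$ in place of $\gamma_n$. By (T2), $m=0$.

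{\em Step 1: decomposition.} Fix $a\in C_c^\infty(-r,r)$ with $\int a=1$. Changing variables from $s$ to $x$, write
\[
\chi m_n\,ds=\big(\partial_x\Phi_n+\kappa_n(t)a(x)\big)dx,\qquad\kappa_n=\int\chi m_n\,ds,
\]
with $\Phi_n$ supported in a fixed compact subset of the chart. We claim that
\begin{equation}\label{Phi}
\begin{gathered}
\|\Phi_n\|_{H^1L^2}+\|\partial_x\Phi_n\|_{L^\infty}+\|\kappa_n\|_{H^1}\le C,\\
\Phi_n\to0\text{ in }L^2H^{3/2},\qquad\kappa_n\to0\text{ uniformly},
\end{gathered}
\end{equation}
and that $\Phi_n$ and $\kappa_n$ vanish at $t=0$.

The functions $m_n$ are uniformly bounded. Since $\nabla^\perp\phi\cdot N_n=-\partial_s(\phi\circ\gamma_n)$,
\begin{equation}\label{primitive}
\int^s\chi m_n=-\chi\,\phi\circ\gamma_n+\int^s(\partial_s\chi)\,\phi\circ\gamma_n-\int^s\chi\psi\cdot N_n .
\end{equation}
The derivative $\partial_t(\phi\circ\gamma_n)=\partial_t\phi\circ\gamma_n+\nabla\phi\circ\gamma_n\cdot v_n$ is bounded in $L^2L^2$. So is the time derivative of the last integral, after integrating by parts in the term containing $\partial_tN_n=\partial_s(v_{n,2},-v_{n,1})$. Passing to the variable $x$ adds a bounded multiple of $v_{n,1}m_n$ to the time derivative. This proves the bounds in \eqref{Phi}. At $t=0$ we have $\gamma_n=\gamma$, so \eqref{primitive} vanishes.

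In the variable $x$, the density of $\chi m_n\,ds$ is $\chi\,(\nabla^\perp\phi(t,x,h_n)-\psi)\cdot(\partial_xh_n,-1)$. Since $h_n\to h$ in $C_tC^1_x$, the fields $\nabla^\perp\phi(t,x,h_n+y)$ converge in $L^2H^1$, and their traces converge in $L^2H^{1/2}$. As functions of $x$, $\psi$ converges in $L^2H^1$, while $\chi$ and $\partial_xh_n$ converge in $L^\infty H^{3/4}$. Functions in $H^{3/4}$ are multipliers on $H^{1/2}$. Hence the density converges in $L^2H^{1/2}$, and its limit is zero because $m=0$. This proves \eqref{Phi}.

{\em Step 2: the flux.} Let $(\hat q_n,\hat\psi_n)$ be the pair (B) with $\tilde q=ba\be_2$, and let $Q$ and $G_n$ be the associated field and function. Test \eqref{pen} with $\kappa_n(t)(\hat q_n,Q\circ\gamma_n)$. Its jump is $\kappa_na\be_2$ on $J$, and zero elsewhere. By \eqref{bounds} and \eqref{transport},
\[
\iint\Lambda_n\kappa_na\,dx\,dt=-\int\kappa_n'\Big(G_n-\rho\int_Ja(\gamma_{n,1})\,v_{n,2}\,ds\Big)dt+O(\|\kappa_n\|_\infty).
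\]
The bracket is relatively compact in $L^2(I)$, by Lemma \ref{BV} and Proposition \ref{compact}. Since $\kappa_n'\rightharpoonup0$ in $L^2(I)$, the right-hand side tends to zero.

{\em Step 3: the part with zero flux.} Fix $A>0$ and $\omega\in C_c^\infty(A,A+1)$ with $\int\omega=1$ and $\int\xi\omega(\xi)\,d\xi=0$. Fix $\vartheta\in C_c^\infty(-1,1)$ equal to $1$ near $0$. For large $M$, and for smooth $\Phi(t,x)$ supported in $t>0$ and in a fixed compact subset of the chart, put
\[
\tilde\Phi(t,x,\lambda)=\vartheta(M\lambda)\int\omega(\xi)\Phi(t,x-\xi\lambda)\,d\xi,\qquad\Psi(t,x,y)=\tilde\Phi(t,x,y-h_n(t,x)).
\]
At $\lambda=0$ we have $\tilde\Phi=\Phi$ and $\partial_\lambda\tilde\Phi=0$. On the arc, therefore, $\nabla^\perp\Psi=(0,\partial_x\Phi)$ and $\partial_t\Psi=\partial_t\Phi$. By Plancherel's theorem, on $\{\lambda>0\}$,
\[
\|\tilde\Phi\|_{H^2}\le C_M\|\Phi\|_{H^{3/2}},\qquad\|\partial_t\tilde\Phi\|_{L^2}\le CM^{-1/2}\|\partial_t\Phi\|_{L^2}.
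\]
The functions $\partial_x^2h_n$ and $\partial_th_n$ are bounded in $L^\infty L^2$. In the derivatives of $\Psi$ they multiply only $\partial_\lambda\tilde\Phi$, whose norm in $L^\infty_xL^2_\lambda$ is at most $C\|\tilde\Phi\|_{H^2}$. Hence, on $\OO_n^J$,
\[
\|\Psi\|_{L^2H^2}+\|\partial_t\Psi\|_{L^2L^2}\le C_M\|\Phi\|_{L^2H^{3/2}}+CM^{-1/2}\|\partial_t\Phi\|_{L^2L^2}.
\]
Test \eqref{pen} with $(1_{\OO_n^J}\nabla^\perp\Psi,0)$, writing the inertial term as
\[
\int_{\OO_n^J}u_n\cdot\nabla^\perp\partial_t\Psi=\int U_n\,\partial_t\Phi\,dx-\int_{\OO_n^J}\partial_t\Psi\operatorname{curl}u_n,\qquad U_n=u_n(t,x,h_n)\cdot(1,\partial_xh_n).
\]
To justify this, first replace $h_n$ in the definition of $\Psi$ by smooth approximations, converging in $L^2H^2\cap H^1L^2\cap C_tC^1_x$. Integrate by parts, and then remove the smoothing. By (G) and \eqref{bounds} we obtain
\begin{multline*}
\Big|\iint\big(\Lambda_n\partial_x\Phi+\rho_FU_n\partial_t\Phi\big)dx\,dt\Big|\\
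\le C_M\|\Phi\|_{L^2H^{3/2}}+CM^{-1/2}\|\partial_t\Phi\|_{L^2L^2}+C\sqrt{\ve_n}\,\|\partial_x\Phi\|_{L^\infty}.
\end{multline*}
The last term comes from the cubic boundary term. For fixed $n$ we have $\Lambda_n,U_n\in L^2L^2$, so by translation and mollification the estimate extends to $\Phi=\Phi_n$. The functions $U_n$ converge in $L^2L^2$, and $\partial_t\Phi_n\rightharpoonup0$ by \eqref{Phi}. Thus $\limsup|\iint\Lambda_n\partial_x\Phi_n|\le CM^{-1/2}$. Let $M\to\infty$.

{\em Step 4: the clamped ends.} Suppose that the parameter is $s=0$; the case $s=L$ is symmetric. A regular vertex is free. Use the original coordinates, and localize so that the slope of the arc is small compared with the angle of $\Omega$ at the origin. For the purpose of Step 1, continue the arc by $\gamma_n=\gamma=(s,0)$ and $\psi=0$ for $s<0$.

The functions $m_n$ and $m$ then agree for $s<0$, while $m=0$ for $s>0$. Apply Step 1 to $m_n-m$, estimating the two terms separately, and take $a$ supported in $x>0$. We obtain \eqref{Phi}, with $\Phi_n$ supported in $x\ge0$.

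In Step 2, choose $b$ so that $\tilde q$ is cut off before it reaches the adjacent rigid face. Lemma \ref{BV} applies to this pair, since $F_n=O(\ve_n)$ on free arcs. In Step 3, the function $\Psi$ is supported, in the fluid, where $x\ge A(y-h_n)$. For large $A$ this cone meets the rigid face only at the origin. The rest of the argument is unchanged.
\end{proof}

\subsection{The repulsive term}
\begin{lemma}\label{sign}
We have $\liminf_n\int_0^T\!\int_\Gamma F_n\cdot\psi\,ds\,dt\ge0$.
\end{lemma}
\begin{proof}
By \eqref{sym}, the integral equals $\int_0^T\!\int_\T f_n\,ds\,dt$, where
\[
f_n(t,s)=10\ve_n\int_\T d^{12}\,\bk(\gamma_n(t,s)-\gamma_n(t,s'))\cdot(\psi(t,s)-\psi(t,s'))\,ds' .
\]
Near a free parameter, $|\gamma_n(s)-\gamma_n(s')|\ge c\,d(s,s')$, so $f_n=O(\ve_n)$. Near a singular parameter, (T3) shows that $\psi(s)=\psi(s')$ unless $|\gamma_n(s)-\gamma_n(s')|\ge c$. Again $f_n=O(\ve_n)$.

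What remains is a compact set $\mathcal Z$ of parameters that belong to dry pairs. It lies in $t>0$, because $\eta_0\in\E$. The functions $g_n$ are bounded in $L^1(V)$ for some neighborhood $V$ of $\mathcal Z$. For parameters in $\Gamma$ this is Lemma \ref{BV}. A parameter in $\Sigma$ is paired with one in $\Gamma$, and the bound follows from the symmetry of $d^{12}|\bk|$.

Let $(t_0,s_0,s_0')$ be a dry pair and let $\delta\le\delta_0$. Take a chart whose top arc contains $s_0$. Then $\nu(t_0,s_0)=-\be_2$. By (T4), the vector $\xi=\psi(t_0,s_0)-\psi(t_0,s_0')$ has $\xi_2\ge0$. Choose the chart so small that $|\psi(t,s)-\psi(t,s')-\xi|\le\delta$ for $s$ and $s'$ on the two arcs. By Lemma \ref{direction},
\[
f_n\ge\tfrac12F_n\cdot\xi-10\delta g_n-C_\delta\ve_n\ge-C\delta g_n-C_\delta\ve_n
\]
near $(t_0,s_0)$, where $C$ depends only on $\|\psi\|_\infty$. Covering $\mathcal Z$ by finitely many such neighborhoods gives $f_n\ge-C\delta g_n1_V-C_\delta\ve_n$ on $[0,T]\times\T$. Integrate, let $n\to\infty$, and then let $\delta\to0$.
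\end{proof}

\subsection{Proofs of the theorems}
\begin{proof}[Proof of Theorem \ref{main}]
Condition 1 of Definition \ref{def} was verified in Section 6. Condition 2 follows from \eqref{pen}, \eqref{Fconv} and Lemmas \ref{penalty} and \ref{sign}.

By \eqref{bounds}, a subsequence of $u_n\cdot\nu$ converges weakly in $L^2((0,T)\times\Sigma_P)$. Let $j$ be its limit. It equals $u\cdot\nu$ at regular parameters. The transport theorem and $\dv u_n=0$ give
\[
\int_0^\infty\!\!\int_{\Omega_n(t)}(\partial_t\theta+u_n\cdot\nabla\theta)+\int_{\Omega^{\eta_0}}\theta(0)=\int_0^\infty\!\!\int_\T\theta\,[u_n]\cdot\nu_n\,dl\,dt .
\]
The part of the last integral off $\Sigma_P$ is $O(\sqrt{\ve_n})$. This yields \eqref{mass}.

Finally, integrate \eqref{penE} against a nonnegative function of time. Use $\ve_nW(\eta_0)\to0$ and weak lower semicontinuity, exhausting the regular parameters by compact sets for the friction term. This gives \eqref{energy}. The stated bound follows from \eqref{bounds} in the same way.
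\end{proof}

\begin{proof}[Proof of Theorem \ref{contact}]
Choose a smooth displacement $\eta_*$ that pulls two fingers of fluid out of $\Omega$ and brings them together along a segment. More precisely, $S>0$, and the curve is injective except that two elastic arcs $J^\pm$ share the segment $\Delta=\{|x|\le r/4,\ y=0\}$. In the square $(-r,r)^2$ they are graphs $h^-\le h^+$, with $|h^\pm|\le r/4$ and with fluid above and below. Raise the upper arc by $1/k$ times a nonnegative bump that is positive on $\Delta$. This gives smooth $\eta_0^k\in\E$, for large $k$, with $\eta_0^k\to\eta_*$ in $H^2$.

Let $\tilde q=\nabla^\perp(a(x)b(y))$, where $a,b\in C_c^\infty(-r,r)$, $b=1$ on $[-r/2,r/2]$, and $a'=-1$ on $\Delta$. For a curve $\gamma$ near $\gamma_*$, let
\[
Y(\gamma)=\big(1_{\{y>h^+\}}\tilde q,\ 1_{J^+}\tilde q\circ\gamma\big).
\]
Take the value of $Y$ at the initial curve as $(u_0,v_0)$. These data are smooth and compatible, and their energy is bounded in $k$.

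Consider any weak solution. By \eqref{energy} and interpolation, the curve stays $C^1$-close to $\gamma_*$ on an interval $[0,t_1]$ independent of $k$. For $t<\min(t_1,T^*)$ the square gives a dry cylinder. With $Y(t)=Y(\gamma(t))$, the pairs $\pm\theta(t)Y(t)$ are test pairs.

Let $\langle\cdot,\cdot\rangle_*$ be the scalar product of the kinetic energy. Below, $o(1)$ tends to zero with $t$, uniformly in $k$. The weak formulation gives, for almost every such $t$,
\[
\langle(u,v)(t),Y(t)\rangle_*=\|Y(0)\|_*^2+O(\sqrt t).
\]
Also $\|Y(t)\|_*^2=\|Y(0)\|_*^2+o(1)$. By \eqref{energy} and the convexity of the elastic energy,
\[
\|(u,v)(t)\|_*^2\le\|Y(0)\|_*^2-2\langle\mathcal L_e\eta_0^k,\eta(t)-\eta_0^k\rangle=\|Y(0)\|_*^2+o(1).
\]
Here we used that the $\mathcal L_e\eta_0^k$ lie in a compact subset of $H^{-2}$, while $\eta(t)-\eta_0^k$ is bounded in $H^2$ and is $O(t)$ in $L^2$. Expanding the square gives $\|(u,v)(t)-Y(t)\|_*=o(1)$.

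Thus over $\Delta$ the velocity of the upper arc is close in $L^2$ to $-\be_2$, and that of the lower arc is close to $0$. Since $\partial_th^\pm=v_2-v_1\partial_xh^\pm$, after reducing $t_1$ we obtain
\[
0\le\frac1{|\Delta|}\int_\Delta(h^+-h^-)(t,x)\,dx\le\frac Ck-\frac t2\qquad\text{for }t<\min(t_1,T^*).
\]
Hence $T^*\le2C/k$ for large $k$.
\end{proof}

\section{Conclusions}
The slip model of Muha and \v Cani\'c has a global weak solution for all data of finite energy with an embedded initial interface, although the interface can degenerate in finite time. No damping, regularization or barrier remains in the limit equations. The friction in the slip condition, together with the viscosity, provides enough control of the fluid in a degenerating domain.

The theorem does not give a complete contact law. On the singular set $\Sg$, and in particular where a film of fluid has been squeezed out, the solution is constrained only by non-interpenetration, the balance of mass, the energy inequality and the balance of resultant forces. We have no estimate on the size of $\Sg$, and we make no claim of uniqueness. Identifying the reaction at contacts on the fluid side remains open. So does the three-dimensional problem, where the energy no longer controls the interface in $C^1$.

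\end{document}
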